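# Long-time asymptotics for the MKdV equation with square integrable data

Claude

*Autonomous unpublished manuscript*

In this paper we determine the long-time behavior, in the $L^2$ norm, of every real square integrable solution of the defocusing modified Korteweg–de Vries (MKdV) equation
$$y_t-6y^2y_x+y_{xxx}=0,\qquad y(x,0)=y_0(x).$$
The amplitude is the one that Deift and Zhou [DZ1] obtained for Schwartz data. The phase in general is not, and we give a formula for it. We also find the weakest weight on $y_0$ under which their formula holds unchanged. Solutions are understood as in [HKV], where the flow on Schwartz space is shown to extend to a jointly continuous map $\mathbb R\times L^2\to L^2$. We write $\|\cdot\|$ for the $L^2$ norm.

The equation is solved by means of the scattering problem
$$\psi_x=\begin{pmatrix}-iz&q\\ \bar q&iz\end{pmatrix}\psi,\qquad q=iy. \tag{1}$$
If $r$ is the reflection coefficient of $y_0$, the Jost solutions form a matrix $m(z;x,t)$, analytic for $z\notin\mathbb R$, with
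$$m_+=m_-\,e^{-i\theta\sigma_3}\begin{pmatrix}1-|r|^2&-\bar r\\ r&1\end{pmatrix}e^{i\theta\sigma_3}\quad\text{on }\mathbb R,\qquad \theta=4tz^3+xz. \tag{2}$$
Here $\sigma_3=\operatorname{diag}(1,-1)$ and $r(-s)=-\overline{r(s)}$. We call $\nu=-(2\pi)^{-1}\log(1-|r|^2)$ the *density* of $y_0$. For $y_0\in L^2$ the density is integrable. However, $r$ need not be continuous, $\sup|r|$ may equal $1$, and $r$ need not determine $y_0$.

Asymptotic formulae of this kind go back to Zakharov and Manakov [ZM]. Its [I] connected them with a model problem solvable by parabolic cylinder functions. Deift and Zhou [DZ1, DZ2] introduced nonlinear steepest descent and proved uniform asymptotics for MKdV with Schwartz data. They later treated the nonlinear Schrödinger (NLS) equation in a weighted Sobolev space [DZ3]. For MKdV, the weakest hypothesis we know of is that of G. Chen and J. Liu [CL], namely $(1+|x|)^sy_0\in L^2$ with $s>1/2$.

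The closest work is that of X. Chen [C] on defocusing NLS. He proves $L^2$ asymptotics for all $L^2$ data, with the classical amplitude. His phase has no closed formula: it is selected from the solutions of a family of approximating inverse problems. He also shows by an example that the classical phase can fail. We share with [C] the rescaling of (2) at almost every stationary point and the use of the conserved mass to obtain strong convergence. The mechanism of our second counterexample is also his.

The new step is the computation of the phase. We do not deform the contour in (2). Instead we compare the solutions of (2) at $(x,t)$ and at $(x',0)$. The Cauchy–Schwarz inequality gives a harmonic function that is nonpositive on $\mathbb R$. The maximum principle then shows that the densities of half-lines are transported with the group velocity. The errors are summable over the $O(\log t)$ dyadic scales that contribute to the phase.

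To state the results, let $\nu(s;X)$ be the density of the truncated initial datum $y_0\mathbf 1_{(X,\infty)}$. For $x<0$ set
$$z_0=\sqrt{|x|/12t},\qquad \varepsilon=(48tz_0)^{-1/2},\qquad \nu_0=\nu(z_0).$$
For a real function $\Psi(z_0,t)$ let
$$y_\Psi=\Big(\frac{\nu_0}{3tz_0}\Big)^{1/2}\cos\Big(16tz_0^3+\arg\Gamma(i\nu_0)-\frac\pi4-\arg r(z_0)+\Psi\Big),$$
with $y_\Psi=0$ if $x\ge0$ or $r(z_0)=0$.

**Theorem 1.** *For every real $y_0\in L^2(\mathbb R)$ we have $\|y(\cdot,t)-y_\Phi(\cdot,t)\|\to0$ as $t\to\infty$, where*
$$\Phi(z_0,t)=2\int_{\varepsilon<|h|<2z_0}\nu(z_0+h;\,th)\,\frac{dh}{h}.$$

**Theorem 2.** *Let $y_0\in L^2$ be real, and put $T(R)=\int_{|x|>R}y_0^2$.*

(a) *If $T(R)=o(1/\log R)$, in particular if $\log^{1/2}(2+|x|)\,y_0\in L^2$, then in Theorem 1 one may replace $\Phi$ by*
$$\Phi_1=2\int_{-z_0}^{z_0-\varepsilon}\frac{\nu(s)}{s-z_0}\,ds.$$

(b) *If $\log(2+|x|)\,y_0\in L^2$, one may replace $\Phi$ by*
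$$\Phi_2=-\nu_0\log(192tz_0^3)+2\int_{-z_0}^{z_0}\frac{\nu(s)-\nu_0}{s-z_0}\,ds.$$
*The improper integral converges in $L^1_{\rm loc}(0,\infty)$ as a function of $z_0$.*

(c) *Both weights are optimal. Let $W\ge1$ be nondecreasing. If $\liminf_{R\to\infty}W(R)/\log^{1/2}R=0$, there is a smooth $y_0$ with $W(|x|)y_0\in L^2$ and $\|y-y_{\Phi_1}\|\not\to0$. If $\liminf_{R\to\infty}W(R)/\log R=0$, there is a smooth $y_0$ with $W(|x|)y_0\in L^2$ such that $\|y-y_\Psi\|\not\to0$ for every $\Psi$ of the form $-\nu_0\log t+\psi(z_0)$.*

*Remark 1.* For Schwartz data, an integration by parts shows that $y_{\Phi_2}$ is the function $y_a$ of [DZ1]. Our convergence is in $L^2$ and has no rate, so it does not contain the uniform estimates that [DZ1] and [CL] prove for their smaller classes of data. The Painlevé region does not appear because it carries no mass in the limit.

*Remark 2.* The formula for $\Phi$ has a simple interpretation. A wave with spectral parameter $s=z_0+h$ lies to the right of $x$ at time $t$ if it started to the right of $12t(s^2-z_0^2)$. For small $h$ this point is comparable to $th$, and the bounded factor turns out not to matter.

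*Remark 3.* The data $y_0=(1+x)^{-1}\mathbf 1_{x>0}$ and $-y_0(-x)$ both have $r(z)=-1/(2z+i)$. Indeed, in the notation of §1, the first has $(a_2,b_2)=(1,0)+\frac{(i,1)}{2z(1+x)}$ for $x\ge0$, and the second has $(a_1,b_1)=(1,0)+\frac{(i,-1)}{2z(1-x)}$ for $x\le0$. Such nonuniqueness is well known (see [VY], [TT]). By Theorem 2(b), the $L^2$ distance between these two distinct solutions tends to zero.

*Remark 4.* The proof also makes the phase explicit for the equation $iq_t+q_{xx}=2|q|^2q$ studied in [C]. For all $L^2$ data,
$$\Big\|q-\Big(\frac{\nu_0}{2t}\Big)^{1/2}\exp i\Big(\frac{x^2}{4t}+\arg\Gamma(i\nu_0)+\frac\pi4-\arg r(z_0)+\Phi\Big)\Big\|\to0,$$
where now $z_0=-x/4t$, $\varepsilon=(8t)^{-1/2}$ and
$$\Phi=2\int_{\varepsilon<|h|<1}\nu(z_0+h;th)\frac{dh}h+2\int_{-\infty}^{-1}\nu(z_0+h)\frac{dh}h .$$
The necessary changes are listed at the end of §5.

## 1. Jost solutions

We use the following known facts about (1) with $q\in L^2$. They come from [SW], [D] and [BG, Theorem 1.1 and §4], and are collected in [C, §2.1], where $r$ has the opposite sign.

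For $z\in\mathbb C_+$ there are solutions $e^{-ixz}(a_1,b_1)^T$ and $e^{ixz}(b_2,a_2)^T$, analytic in $z$, with $(a_1,b_1)\to(1,0)$ as $x\to-\infty$ and $(a_2,b_2)\to(1,0)$ as $x\to+\infty$. The quotients $f_j=b_j/a_j$ satisfy $|f_j|<1$. The Wronskian is $a=a_1a_2(1-f_1f_2)$. The functions $a_1$ and $a_2$ are themselves the Wronskians for $q\mathbf 1_{(-\infty,x)}$ and $q\mathbf 1_{(x,\infty)}$. Almost everywhere on $\mathbb R$,
$$|a_j|^2-|b_j|^2=1,\qquad re^{2ixs}=(b_1\bar a_2-a_1\bar b_2)/a,\qquad \pi\nu=\log|a|.$$
Moreover
$$\log a(z)=-i\int\frac{\nu(s)}{s-z}\,ds,\qquad \int\nu=\tfrac12\|q\|^2. \tag{3}$$
Thus $\log|a(\xi+i\delta)|=\pi P_\delta*\nu(\xi)\ge0$, where $P_\delta$ is the Poisson kernel. If $q_n\to q$ in $L^2$, then $a_j,b_j$ converge locally uniformly in $\mathbb C_+$, and their boundary values converge locally in measure.

Take $q=iy(\cdot,t)$. Then $a$ and $\|y\|$ are independent of $t$, and the reflection coefficient at time $t$ is $re^{8its^3}$. This is classical for Schwartz data and follows in general by continuity. Hence on $\mathbb R$
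$$a_1/a=\bar a_2+re^{2i\theta}b_2,\qquad b_1/a=\bar b_2+re^{2i\theta}a_2. \tag{4}$$
This is (2) for
$$m=\begin{pmatrix}a_1/a&b_2\\ b_1/a&a_2\end{pmatrix}\ \text{ in }\mathbb C_+,\qquad m(z)=\sigma_1\overline{m(\bar z)}\sigma_1,\qquad \sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$

We draw three consequences. First, the Riccati equation for $f_2$ integrates to
$$f_2(x)=-i\int_x^\infty e^{2iz(X-x)}\,y(X)\big(1+f_2(X)^2\big)\,dX, \tag{5}$$
and there is a similar formula for $f_1$. Hence $f_j\to0$ as $|x|\to\infty$, and
$$|f_j|\le y^*(x,t)/\operatorname{Im}z, \tag{6}$$
where $^*$ denotes the uncentered Hardy–Littlewood maximal function.

Second, (1) gives $\partial_x(|a_2|^2-|b_2|^2)=-4\operatorname{Im}z\,|b_2|^2$. So $|a_2|^2-|b_2|^2$ decreases in $x$ from $|a|^2$ to $1$. Together with the analogous fact for $j=1$, this yields
$$1\le|a_j|^2(1-|f_j|^2)\le|a|^2,\qquad \int_{\mathbb R}\frac{|f_j|^2}{1-|f_j|^2}\,dx=\frac{\log|a(z)|}{2\operatorname{Im}z}. \tag{7}$$
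As in [C, §2.2], the first inequality gives a harmonic majorant:
$$\Big|\frac{a_j}{a}\Big|^2\le H:=\frac{1-|f_1f_2|^2}{|1-f_1f_2|^2}=\operatorname{Re}\frac{1+f_1f_2}{1-f_1f_2}. \tag{8}$$

Third, cut any potential at a point into two parts, with densities $\nu_1$ and $\nu_2$. On $\mathbb R$,
$$\pi(\nu-\nu_1-\nu_2)=\log|1-f_1f_2|,\qquad 2\pi\nu_j=\sum_{n\ge1}|f_j|^{2n}/n. \tag{9}$$
By Cauchy–Schwarz, $|\nu-\nu_1-\nu_2|\le2\sqrt{\nu_1\nu_2}$. Thus each of $\sqrt\nu,\sqrt{\nu_1},\sqrt{\nu_2}$ is at most the sum of the other two. With (3) we obtain
$$\|\nu(\cdot;X)-\nu(\cdot;X')\|_{L^1}\le\|y_0\|\,\|y_0\|_{L^2(X,X')},\qquad-\infty\le X<X'\le\infty. \tag{10}$$
In particular $\nu(s;X)$ has a jointly measurable version, and $\Phi$ is defined for almost every $z_0$.

## 2. A comparison inequality

In this section a prime marks a quantity evaluated at a second point $(x',t')$.

**Lemma 1.** *Let $\xi\in\mathbb R$, $0<\delta\le\rho/2$, $z=\xi+i\delta$ and $z_*=\xi+i\rho$. Suppose that*

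- *$\operatorname{Im}(\theta-\theta')\ge0$ on the half-disc $\{\zeta\in\mathbb C_+:|\zeta-\xi|\le2\rho\}$;*
- *$\log|a(z_*)|\le K$;*
- *$|f_1|,|f_2|,|f_1'|,|f_2'|$ are at most $1/2$ at $z_*$, and at most $\kappa\le1/2$ at $z$.*

*Then, with $C_K$ depending only on $K$,*
$$\log|a_2(z)|\le\log|a_2'(z)|+C_K(\kappa^2+\delta/\rho).$$

*Proof.* Only values at two points of $\mathbb C_+$ are involved, and the argument tolerates a small increase in the constants. By approximation we may therefore take $y_0$ in Schwartz space, so that all functions are continuous up to $\mathbb R$. Put
$$A=\frac{a_2a_1'}{a},\qquad B=Af_2f_1'e^{2i(\theta-\theta')},\qquad U=\frac1a\big(a_2,\ e^{-2i\theta}b_1\big).$$
On $\mathbb R$ write $c=e^{-2i\theta}\bar b_2$, so that $U=(a_2/a,\ c+ra_2)$ by (4). Using $|a|^{-2}=1-|r|^2$ and (4) again, we find
$$\langle U,U'\rangle=a_2(\bar a_2'+r\bar c')+c\,(\bar c'+\bar r\bar a_2')=A+\bar B.$$
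(This Hermitian form underlies the Faddeev–Marchenko spaces of [VY].) When the two points coincide, the identity gives $|U|^2=H$.

Choose $\alpha$ with $e^{i\alpha}A(z)=|A(z)|$. The harmonic function
$$g=\operatorname{Re}(e^{i\alpha}A+e^{-i\alpha}B)-\tfrac12(H+H')$$
equals $-\frac12|e^{i\alpha}U-U'|^2\le0$ on $\mathbb R$. At $z_*$ we have $H,H'\le2$. So on the half-disc, (8) and Harnack's inequality give
$$g(\zeta)\le2|A|\le2|a|\sqrt{HH'}\le C|a(\zeta)|\,\rho/\operatorname{Im}\zeta .$$

We next find a semicircle on which $a$ is bounded. The part of $\nu$ outside $[\xi-4\rho,\xi+4\rho]$ contributes at most $CK$ to $\log|a|$ on the half-disc. The part inside has integral at most $CK\rho$. By the weak type inequality for the nontangential maximal function, there is $\rho_1\in[\rho,2\rho]$ such that the Poisson integral of this part is at most $CK$ in both cones $|\operatorname{Re}\zeta-(\xi\pm\rho_1)|\le\operatorname{Im}\zeta$. These cones cover the semicircle $|\zeta-\xi|=\rho_1$, so $|a|\le e^{CK}$ on it.

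In the half-disc of radius $\rho_1$, harmonic measure at $z$ has density at most $C\delta\rho^{-3}\operatorname{Im}\zeta$ on the semicircle, as one sees by odd reflection. Hence $g(z)\le C_K\delta/\rho$, and so
$$(1-\kappa^2)|A(z)|\le\frac{1+\kappa^2}{1-\kappa^2}+C_K\frac\delta\rho .$$
Since $a_2/a_2'=A(1-f_1'f_2')$, the lemma follows. ∎

We shall compare $(x,t)$, where $x=-12tz_0^2$, with $(x',0)$. In that case
$$\operatorname{Im}(\theta-\theta')(\zeta)=\big(t\,\omega(\zeta)-x'\big)\operatorname{Im}\zeta,\qquad \omega(\zeta)=12\big((\operatorname{Re}\zeta)^2-z_0^2\big)-4(\operatorname{Im}\zeta)^2. \tag{11}$$
When this is negative, we use Lemma 1 with the two points interchanged.

## 3. The phase

Fix a compact interval $J\subset(0,\infty)$, and let $x=-12tz_0^2$ with $z_0\in J$. From now on constants may depend on $J$ and $\|y_0\|$. For $K\ge1$ let
$$G_t=\{z_0\in J:\ \nu^*(z_0)\le K,\ \ y^*(x,t)\le Kt^{-1/2}\}.$$
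By the maximal theorem, $|J\setminus G_t|\le C/K$. For $z_0\in G_t$, (6) and (3) give
$$|f_j(x,t,z)|\le\frac{K}{\sqrt t\operatorname{Im}z},\qquad \log|a(z)|\le CK\Big(1+\frac{|\operatorname{Re}z-z_0|}{\operatorname{Im}z}\Big). \tag{12}$$

Call a sequence $t_n\to\infty$ *good* for $z_0$ if, for some $K$, $z_0\in G_{t_n}$ for all $n$. Suppose that for almost every $z_0$ a function $F(z_0,t)$ tends to $0$ along all good sequences. Then $F\to0$ in measure on $J$, by dominated convergence and the bound on $|J\setminus G_t|$.

Let $u(s)=\pi^{-1}\log|a_2(x,t,s)|$ be the density of $y(\cdot,t)\mathbf 1_{(x,\infty)}$.

**Lemma 2.** *Along a good sequence, $u\,ds\to\nu\mathbf 1_{[-z_0,z_0]}\,ds$ against continuous functions vanishing at infinity.*

*Proof.* The masses are bounded by (3). By (7) and (12), any limit point $\mu$ satisfies $P_\delta*\mu\le P_\delta*\nu$ for all $\delta>0$. Hence $\mu=u_\infty\,ds$ with $0\le u_\infty\le\nu$.

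Fix $\xi\ne\pm z_0$ and take $x'=6t(\xi^2-z_0^2)$. Then (11) has the sign of $x'$ on a half-disc about $\xi$ whose radius $2\rho$ is independent of $t$. At fixed points of $\mathbb C_+$ the four functions $f_j,f_j'$ tend to $0$.

If $|\xi|>z_0$, then $a_2'\to1$, and Lemma 1 gives $P_\delta*u_\infty(\xi)\le C_\xi\delta$. If $|\xi|<z_0$, then $a_2'\to a$, and it gives $P_\delta*u_\infty(\xi)\ge P_\delta*\nu(\xi)-C_\xi\delta$. Let $\delta\to0$. ∎

We turn to the scales between $t^{-1/2}$ and $1$. For $d\ge t^{-1/2}$ put
$$\lambda=d\sqrt t,\qquad\delta=d\lambda^{-1/2},\qquad\text{so that}\qquad t\delta^2=\lambda,\quad td\delta=\lambda^{3/2}.$$
Let $\varphi$ be supported in $d/2\le|h|\le2d$ and have total variation $O(1/d)$. Evaluating $a_2,b_2$ at $(X,0,\xi+i\delta)$, define
$$n(X,\xi)=\frac1\pi\log|a_2|=P_\delta*\nu(\cdot;X)(\xi),\qquad N(X,\xi)=\frac1{2\pi}\log(|a_2|^2-|b_2|^2).$$
The function $N$ decreases in $X$ from $P_\delta*\nu$ to $0$, and $0\le n-N\le|f_2|^2/(1-|f_2|^2)$. By (3) and (7), for each fixed $c>0$,
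$$\int n(X,\xi)\,d\xi=\frac12\int_X^\infty y_0^2,\qquad\iint|\varphi(h)|\,(n-N)(cth,\xi)\,d\xi\,dh\le\frac{C}{c\,td\delta}=O(\lambda^{-3/2}). \tag{13}$$
Set
$$V(z_0)=\int\varphi(h)\,\nu(z_0+h;th)\,dh,\qquad\tilde V(z_0)=\int\varphi(h)\,N(th,z_0+h)\,dh.$$

**Lemma 3.** *We have $\|V(\cdot+k)-V\|_{L^1}\le C(|k|/d)^{1/2}$ and $\|V-\tilde V\|_{L^1}\le C\lambda^{-1/4}$.*

*Proof.* Write $V(z_0+k)=\int\varphi(h-k)\,\nu(z_0+h;t(h-k))\,dh$. Replacing $\varphi(h-k)$ by $\varphi(h)$ costs $C\min(1,|k|/d)$ in $L^1$. By (10) and Cauchy–Schwarz, replacing $t(h-k)$ by $th$ then costs at most
$$C\|\varphi\|\Big(\int\|y_0\|^2_{L^2(t(h-k),\,th)}\,dh\Big)^{1/2}\le C(|k|/d)^{1/2}.$$
This proves the first estimate. Integrating it against $P_\delta(k)$ gives $\|V-P_\delta*V\|_{L^1}\le C\lambda^{-1/4}$. Finally $P_\delta*V(z_0)=\int\varphi(h)\,n(th,z_0+h)\,dh$, and (13) applies. ∎

**Lemma 4.** *There are $d_0\in(0,\min J)$ and $\gamma>2$, depending only on $J$, with the following property. If $d\le d_0$, $\lambda\ge\lambda_0(K)$ and $\varphi''=O(d^{-3})$, then*
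$$\int_{G_t}\Big|\int\varphi(h)\,u(z_0+h)\,dh-V(z_0)\Big|\,dz_0\le C_K\lambda^{-1/4}+C\int_{td/2\gamma<|X|<2\gamma td}y_0^2 .$$

*Proof.* Let $z_0\in G_t$. We have $|\varphi-P_\delta*\varphi|\le C(\delta/d)P_d$, and $P_d*u(z_0)\le C_K$ by (7) and (12). So we may replace $u$ by $P_\delta*u$ at a cost $C_K\lambda^{-1/2}$.

Let $\xi=z_0+h$ with $h\in\operatorname{supp}\varphi$, and let $\rho=d/8$. For small $d_0$ and large $\gamma$, the function $\omega$ in (11) lies between $2h/\gamma$ and $\gamma h/2$ throughout the half-disc of Lemma 1.

By (7) and (12), $\int|f_j(X,0,\zeta)|^2dX\le C_Kd/\delta^2$ both for $\zeta=\xi+i\delta$ and for $\zeta=\xi+i\rho$. We can therefore pick a point between $th/\gamma$ and $2th/\gamma$ at which all four of these integrands are at most $C_K/\lambda$. We pick a second such point between $\gamma th/2$ and $\gamma th$. At $(x,t)$ the same bounds hold by (12).

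At the two chosen points (11) has opposite signs, and $n-N\le C_K/\lambda$. Apply Lemma 1 with each of them, and use the monotonicity of $N$. We find that, up to an error $C_K\lambda^{-1/2}$, the number $P_\delta*u(\xi)$ lies between $N(th/\gamma,\xi)$ and $N(\gamma th,\xi)$. So does $N(th,\xi)$. Therefore
$$|P_\delta*u(\xi)-N(th,\xi)|\le\operatorname{sgn}h\,\big[N(th/\gamma,\xi)-N(\gamma th,\xi)\big]+C_K\lambda^{-1/2}.$$
Multiply by $|\varphi(h)|$ and integrate in $h$ and $z_0$. The first term on the right is nonnegative, so its integral may be extended to all $z_0\in\mathbb R$ and evaluated by (13). Lemma 3 completes the proof. ∎

Now let $L$ be a large parameter, and put
$$\eta=Lt^{-1/2},\qquad\ell=\eta/\varepsilon=L\sqrt{48z_0}.$$
We write $F\approx F'$ if, for every $\sigma>0$,
$$\lim_{L\to\infty}\limsup_{t\to\infty}\big|\{z_0\in J:|F-F'|>\sigma\}\big|=0.$$
It suffices to check this on $G_t$ for each fixed $K$.

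**Lemma 5.** $\ \operatorname{Im}\log a_2(x,t,z_0+i\eta)\approx-\tfrac12\Phi-\nu_0\log\ell$.

*Proof.* By (3), the left side is $-\int Q(h)\,u(z_0+h)\,dh$, where $Q(h)=h/(h^2+\eta^2)$. We first show that $u(z_0+h)$ may be replaced by $\tilde u(h)=\nu(z_0+h;th)\mathbf 1_{|h|<2z_0}$.

Use a smooth dyadic partition of unity to split $Q$ into three parts:

- an outer piece, supported in $|h|\ge d_0$;
- pieces $\varphi$ as in Lemma 4, at the scales $d=2^{-j}d_0$ with $\lambda\ge\sqrt L$;
- an inner piece, supported in $|h|\le2\sqrt{L/t}$.

The outer piece converges uniformly as $t\to\infty$. By Lemma 2 and (10), its integrals against $u$ and $\tilde u$ have the same limit in measure.

By Lemma 4, the dyadic pieces give a total error in $L^1(G_t)$ of at most $C_KL^{-1/8}+CT(\sqrt{Lt}/2\gamma)$.

The inner piece is bounded by $CL^{-1/2}P_\eta$. Its integral against $u$ is thus at most $C_KL^{-1/2}$ on $G_t$, by (7) and (12). Its integral against $\tilde u$ is $O(L^{-1/2})$ in $L^1(J)$, by (3).

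It remains to compare $\int Q\tilde u$ with $\Phi/2$. Putting $h=\sigma t^{-1/2}$, we have
$$\int Q\tilde u\,dh-\frac\Phi2=\int\Big[\frac{\sigma}{\sigma^2+L^2}-\frac{\mathbf 1_{|\sigma|>(48z_0)^{-1/2}}}{\sigma}\Big]\tilde u(\sigma t^{-1/2})\,d\sigma .$$
The bracket has an integrable majorant independent of $z_0\in J$, and its integral over $\sigma<0$ is $\log\ell$. By (10), $\tilde u(\sigma t^{-1/2})\to\nu_0\mathbf 1_{\sigma<0}$ boundedly in $L^1(J)$ for each $\sigma\ne0$. So the right side tends to $\nu_0\log\ell$ in $L^1(J)$. ∎

## 4. The model problem

Let
$$\beta=\sqrt{\nu_0}\,\exp i\big(\arg\Gamma(i\nu_0)-\pi/4-\arg r(z_0)\big),$$
with $\beta=0$ if $r(z_0)=0$. Consider (2) with $r$ replaced by the constant $r(z_0)$ and $\theta$ replaced by $\zeta^2/4$. This problem has a classical solution in parabolic cylinder functions ([I], [DZ2]). With $\varkappa=e^{-i\pi/4}$ and $c=e^{\pi\nu_0/4}$, it is given in $\mathbb C_+$ by
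$$M(\zeta)=\begin{pmatrix}c^{-3}D_{i\nu_0}(\varkappa^3\zeta)&c\beta\varkappa D_{-i\nu_0-1}(\varkappa\zeta)\\ c^{-3}\bar\beta\varkappa^3D_{i\nu_0-1}(\varkappa^3\zeta)&cD_{-i\nu_0}(\varkappa\zeta)\end{pmatrix}e^{i\zeta^2\sigma_3/4},$$
and in $\mathbb C_-$ by $M(\zeta)=\sigma_1\overline{M(\bar\zeta)}\sigma_1$. The matrix $M$ is bounded and has determinant $1$. As $\zeta\to i\infty$,
$$\zeta^{i\nu_0}M_{22}\to1,\qquad\zeta^{1+i\nu_0}M_{12}\to\beta. \tag{14}$$

**Lemma 6.** *For almost every $z_0$, along every good sequence, and for every $\zeta\in\mathbb C_+$,*
$$e^{-16itz_0^3}\,(b_2/\bar a_2)(x,t,z_0+\varepsilon\zeta)\to M_{12}(\zeta)/\overline{M_{22}(\zeta)}.$$

*Proof.* Let $z_0$ be a Lebesgue point of the bounded functions $r$ and $1/a$, with $|r(z_0)|<1$ and $1/a(z_0)\ne0$. Then $a(z_0+\varepsilon\zeta)\to a(z_0)$ in $\mathbb C_+$. Put
$$m_t(\zeta)=e^{-8itz_0^3\sigma_3}\,m(z_0+\varepsilon\zeta)\,e^{8itz_0^3\sigma_3}.$$
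Since $\theta(z_0+\varepsilon\zeta)=-8tz_0^3+\zeta^2/4+4t\varepsilon^3\zeta^3$, the jump of $m_t$ converges to that of $M$, boundedly and locally in measure.

Divide $m_t$ by $a(z_0+\varepsilon\zeta)$ in $\mathbb C_+$, and by $\overline{a(z_0+\varepsilon\bar\zeta)}$ in $\mathbb C_-$. This multiplies the jump by $\bar a/a$, which converges in the same sense. In $\mathbb C_+$, the squared moduli of the entries of the quotient are majorized by $H$, by (8). By (12), $H\le2$ at the fixed point $\zeta=2iK\sqrt{48z_0}$. So the quotients are bounded in $(\zeta\pm i)H^2(\mathbb C_\pm)$.

Pass to a weakly convergent subsequence. Weak $L^2$ limits are preserved under multiplication by functions that converge boundedly and locally in measure. Hence $m_t$ converges off $\mathbb R$ to a matrix $m_\infty\in(\zeta\pm i)H^2(\mathbb C_\pm)$ with the same jump, symmetry and determinant as $M$.

The matrix $E=m_\infty M^{-1}$ has no jump. The boundary value of $(E(\zeta)-E(i))/(\zeta-i)$ therefore belongs to both $H^2(\mathbb C_+)$ and $H^2(\mathbb C_-)$, so $E$ is constant. By (12), $(m_\infty)_{12}/(m_\infty)_{22}\to0$ as $\zeta\to i\infty$, and then (14) forces $E_{12}=0$. The symmetry and the determinant now give $E=e^{i\alpha\sigma_3}$ with $\alpha$ real.

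The factor $e^{i\alpha}$ cancels in $(m_\infty)_{12}/\overline{(m_\infty)_{22}}$. So the limit is the stated one for every subsequence. ∎

Since $f_2=(b_2/\bar a_2)\,e^{-2i\operatorname{Im}\log a_2}$, Lemmas 5 and 6 and (14) give
$$i\ell\,f_2(x,t,z_0+i\eta)\approx\beta\,e^{16itz_0^3+i\Phi}. \tag{15}$$

## 5. Proof of Theorem 1

For $x<0$ put
$$w(x)=2\eta\int_x^\infty e^{2i(z_0+i\eta)(X-x)}y(X,t)\,dX,\qquad w_a(x)=2\varepsilon\beta e^{16itz_0^3+i\Phi}.$$
Then $\|w\|\le\|y_0\|$ and $y_\Phi=2\operatorname{Re}w_a$. Since $|dx|=24tz_0\,dz_0$ and $\nu$ is even, (3) gives
$$2\|w_a\|^2=4\int_0^\infty\nu=\|y_0\|^2 .$$

Take $z=z_0+i\eta$. For $X\ge x$, (5) gives $|f_2(X)|\le y^*(x,t)\,(2(X-x)+1/\eta)$. Inserting this in (5), we obtain on $G_t$
$$|2i\eta f_2(x)-w(x)|\le Cy^*(x,t)^3\eta^{-2}\le CK^3L^{-2}t^{-1/2}.$$
So (15) implies $\sqrt t\,(w-w_a)\approx0$.

Let $\chi=\chi(z_0)$ be smooth and supported in $J$, with $0\le\chi\le1$. As functions of $z_0$, $\sqrt t\,(w-w_a)$ is bounded in $L^2(J)$ and $\sqrt t\,|w_a|$ is a fixed element of $L^2(J)$. Hence
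$$\lim_{L\to\infty}\limsup_{t\to\infty}\Big|\int\chi^2\,\bar w_a\,(w-w_a)\,dx\Big|=0. \tag{16}$$

Now differentiate $w$. On $\operatorname{supp}\chi$ we have $dz_0/dx=O(1/t)$, and so
$$w_x=-2iz_0w+2\eta(w-y)+\mathcal E,\qquad\|\mathcal E\|_{L^2(\operatorname{supp}\chi)}\le C/(t\eta).$$
Multiply by $\chi\bar w$, integrate, and take real parts. Since $\chi_x=O(1/t)$,
$$\int\chi\,y\operatorname{Re}w\,dx=\int\chi|w|^2dx+O(L^{-2})+o(1).$$
Multiplying instead by $\chi^2w/z_0$ gives $\int\chi^2w^2dx=o(1)$. Since $4(\operatorname{Re}w)^2=2|w|^2+2\operatorname{Re}w^2$ and $\chi^2\le\chi$, it follows that
$$\|y-2\chi\operatorname{Re}w\|^2\le\|y_0\|^2-2\|\chi w\|^2+O(L^{-2})+o(1). \tag{17}$$
Expand $\|\chi w\|^2$ about $\chi w_a$ and use (16). The result is
$$\limsup_{L\to\infty}\limsup_{t\to\infty}\Big(\|y-2\chi\operatorname{Re}w\|^2+2\|\chi(w-w_a)\|^2\Big)\le4\int_0^\infty(1-\chi^2)\,\nu .$$
Also $\|(1-\chi)w_a\|^2=2\int_0^\infty(1-\chi)^2\nu$. By the triangle inequality, $\limsup_{t\to\infty}\|y-y_\Phi\|^2$ is at most an absolute constant times $\int_0^\infty(1-\chi^2)\nu$. Since $J$ and $\chi$ are arbitrary, Theorem 1 is proved. ∎

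For Remark 4, use the $L^2$ flow of NLS, put $y=-iq$ and $\theta=2tz^2+xz$, and let $J$ be any compact interval. The following changes are needed.

- In (5), $y(1+f_2^2)$ becomes $y+\bar yf_2^2$.
- In (11), $\omega=4(\operatorname{Re}\zeta-z_0)$.
- In Lemma 2, take $x'=2t(\xi-z_0)$. The limit is $\nu\mathbf 1_{(-\infty,z_0]}$.
- In Lemma 5, take $d_0<1/2$, and let $\tilde u$ equal $\nu(z_0+h;th)$ for $|h|<1$ and $\nu(z_0+h)\mathbf 1_{h<0}$ otherwise.
- The phase $16tz_0^3$ becomes $4tz_0^2$.
- Now $\|w_a\|=\|y_0\|$, and (17) becomes $\|y-\chi w\|^2\le\|y_0\|^2-\|\chi w\|^2+O(L^{-2})+o(1)$.

## 6. Proof of Theorem 2

If $\Phi-\Psi\to0$ in measure on each $J$, then $\|y_\Phi-y_\Psi\|\to0$ by dominated convergence. Put
$$\Lambda=\int_{t^{-1/2}<|h|<1}\big[\nu(z_0+h;th)-\nu(z_0+h)\mathbf 1_{h<0}\big]\frac{dh}h,\qquad S_\tau[\nu]=\int_\tau^1\big[\nu(z_0-h)-\nu(z_0)\big]\frac{dh}h.$$
These ranges of $h$ differ from the ones in $\Phi$ and $\Phi_1$ by sets of bounded logarithmic measure. By (10) and the continuity of translation, we have in $L^1(J)$
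$$\Phi=\Phi_1+2\Lambda+o(1), \tag{18}$$
$$\Phi_1=-\nu_0\log(192tz_0^3)-2S_{t^{-1/2}}[\nu]-2\int_1^{2z_0}\big[\nu(z_0-h)-\nu_0\big]\frac{dh}h+o(1). \tag{19}$$

*Proof of* (a). Split $\Lambda$ using $\varphi=h^{-1}\mathbf 1_{d/2<|h|\le d}$, where $d=2^{-j}$ and $\lambda\ge L\ge2$. By Lemma 3, the bracket in each piece may be replaced by
$$N(th,z_0+h)-P_\delta*\nu(z_0+h)\mathbf 1_{h<0}$$
at a cost $C\lambda^{-1/4}$ in $L^1$. (The translation estimate in that lemma holds equally for the term $\nu\mathbf 1_{h<0}$.)

The new bracket has the sign of $h$. So by (13), the piece has $L^1$ norm at most $C\lambda^{-1/4}+CT(\sqrt t)$. Estimating the remaining range $|h|\le Lt^{-1/2}$ by (10), we obtain
$$\|\Lambda\|_{L^1}\le CL^{-1/4}+CT(\sqrt t)\log t+CT(\sqrt t)^{1/2}\log L .$$
Let $t\to\infty$ and then $L\to\infty$. Thus $\Lambda\to0$, and (18) gives (a). ∎

*Proof of* (b). By (a) and (19), it suffices to show that $S_\tau[\nu]$ converges in $L^1(J)$ as $\tau\to0$.

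Let $\nu_R$ be the density of $y_0\mathbf 1_{[-R,R]}$, where $R\ge1$. The triangle inequality following (9) gives $\|\sqrt\nu-\sqrt{\nu_R}\|^2\le T(R)$.

For the truncated potential, (1) gives $\partial_x(a_1\partial_za_2-b_1\partial_zb_2)=2ib_1b_2$. Hence $\partial_za=-2i\int_{-R}^Rb_1b_2\,dx$, and
$$\partial_\delta\log|a(s+i\delta)|=\int_{-R}^R(H-1)\,dx\ge-2R .$$
Thus $\nu_R\le P_\delta*\nu_R+R\delta$ for every $\delta>0$. Also
$$\int(P_\delta*\nu_R-\nu_R)P_1=\int\nu_R\,(P_{1+\delta}-P_1)=O(\delta).$$
Together these show that $P_\delta*\nu_R-\nu_R=O(R\delta)$ in $L^1_{\rm loc}$. So for $0<h<1$,
$$\nu_R(\cdot-h)-\nu_R=O(R\delta+h/\delta)\quad\text{in }L^1_{\rm loc}.$$

Let $g$ be $\sqrt\nu$ times a smooth compactly supported function equal to $1$ on $J+[-1,1]$, and put $\Delta_hg=g(\cdot-h)-g$. Take $R=h^{-1/2}$ and $\delta=h^{3/4}$, and use $|\sqrt A-\sqrt B|^2\le|A-B|$. This gives
$$\|\Delta_hg\|^2\le C\big(T(h^{-1/2})+h^{1/4}\big).$$
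The hypothesis on $y_0$ therefore implies
$$\int_0^1\|\Delta_hg\|^2\log\frac2h\,\frac{dh}h<\infty. \tag{20}$$
For large $|k|$ we have $\int_0^1|e^{-ihk}-1|^2\log(2/h)\,dh/h\ge c\log^2|k|$. So (20) and Plancherel's theorem give $\log(2+|k|)\,\hat g\in L^2$.

On $J$ we have $\nu(\cdot-h)-\nu=2g\Delta_hg+(\Delta_hg)^2$. The integral of the second term against $dh/h$ converges in $L^1$ by (20). The integral $\int_\tau^1\Delta_hg\,dh/h$ converges in $L^2$, because the multipliers $\int_\tau^1(e^{-ihk}-1)\,dh/h$ converge pointwise and are $O(\log(2+|k|))$ uniformly in $\tau$. ∎

*Proof of* (c). Fix a real nonzero $p\in C_c^\infty(0,1)$, and put $\hat p(s)=\int p(x)e^{2isx}dx$. Let
$$y_0=p+\sum_{n\ge1}c_n\,p(\cdot-R_n),$$
where $c_n=(\log R_n)^{-1/2}$ in the first case and $c_n=(\log R_n)^{-1}$ in the second. By the hypothesis on $W$, the $R_n$ can be chosen inductively, growing as fast as we please, with $c_nW(R_n+1)\le2^{-n}$. Then $W(|x|)y_0\in L^2$.

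Let $r^{(n)}$ and $\nu^{(n)}$ belong to the $n$th partial sum. They are Schwartz functions. The scattering data depend locally Lipschitz continuously on $q\in L^1$, so these functions are uniformly within $O(c_{n+1})$ of $r$ and $\nu$. Choose $J$ on which $r^{(0)}\hat p\ne0$, and take $R_1$ so large that $r\ne0$ on $J$. For the datum $cp$ with $c$ small, uniformly on $\mathbb R$,
$$f_2(0,s)=-ic\,\hat p(s)+O(c^3),\qquad\text{and the density is }\ c^2|\hat p|^2/2\pi+O(c^4). \tag{21}$$

In each case we shall choose times $t_n\to\infty$ along which $e^{i(\Phi-\Psi)}$ does not tend to $1$ in measure on $J$.

*First case.* Here $\Psi=\Phi_1$. Take $t_n=R_n>(R_{n-1}+1)^2$. For $h<0$ the bracket in $\Lambda$ vanishes. For $t_n^{-1/2}<h<1$ it is the density of $\sum_{m\ge n}c_mp(\cdot-R_m)$, which is $c_n^2(|\hat p|^2/2\pi+o(1))$. By (18), $\Phi-\Phi_1\to|\hat p(z_0)|^2/2\pi$ along $t_n$. This limit is real analytic and nonconstant, so it lies outside $2\pi\mathbb Z$ almost everywhere.

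*Second case* (compare [C, Theorem 1.1]). Here $\Psi=-\nu_0\log t+\psi(z_0)$. We have $T(R)=O(\log^{-2}R)$, so $\Phi-\Phi_1\to0$ by the proof of (a). After $R_n$ is fixed, choose $t_n$ and then $R_{n+1}$ so large that
$$\big\|S_{t_n^{-1/2}}[\nu]-S_0[\nu^{(n)}]\big\|_{L^\infty}\to0,\qquad\sup_{|k|\le t_n^{-3/4}}\|\nu(\cdot+k)-\nu\|_{L^\infty}\log t_n\to0. \tag{22}$$
If $e^{i(\Phi-\Psi)}\to1$ in measure along $t_n$, then by (19) the sequence $\exp(-2iS_0[\nu^{(n)}])$ converges in measure on $J$. We show that it does not.

Cut the $n$th partial sum at $R_n$, where $f_1=r^{(n-1)}e^{2iR_ns}$. By (9) and (21),
$$\nu^{(n)}-\nu^{(n-1)}=c_n\operatorname{Re}\big(F_ne^{2iR_ns}\big)+E_n,\qquad F_n=\frac i\pi\,r^{(n-1)}\hat p,$$
with $E_n=O(c_n^2)$ and $E_n'=O(R_n)$. Splitting the integral at $h=R_n^{-2}$ shows that $S_0[E_n]\to0$. Also
$$S_0[F_ne^{2iR_ns}]=-F_n(z_0)e^{2iR_nz_0}\log R_n+O(\|F_n\|_{C^1}),$$
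and $F_n$ is fixed before $R_n$ is chosen. Hence, with $F=ir\hat p/\pi$,
$$S_0[\nu^{(n)}]-S_0[\nu^{(n-1)}]=-\operatorname{Re}\big(F(z_0)e^{2iR_nz_0}\big)+o(1).$$
Since $F$ is continuous and nonzero on $J$, the right side does not tend to $0$ modulo $\pi$ in measure. This proves the claim.

*Conclusion in both cases.* Put $D=\beta(e^{i\Phi}-e^{i\Psi})$. This function is bounded, and we have shown that $\int_J|D|^2\not\to0$ along $t_n$.

Up to functions independent of $t$ and terms that are $o(1)$ in $L^1_{\rm loc}$, the phases $\Phi$ and $\Phi_1$ are integrals over $t^{-1/2}<|h|<1$. By the first estimate of Lemma 3, summed over dyadic scales, a translation by $|k|\le t^{-3/4}$ changes these integrals by $O(t^{-1/8})$ in $L^1$. Using also (22) in the second case, we see that along $t_n$ the function $D$ differs by $o(1)$ in $L^1(J)$ from its mollification at scale $t^{-3/4}$.

An integration by parts now gives $\int_Je^{32itz_0^3}D^2\,dz_0\to0$. Therefore, along $t_n$,
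$$\|y_\Phi-y_\Psi\|^2\ge8\int_J\big(\operatorname{Re}\,e^{16itz_0^3}D\big)^2dz_0=4\int_J|D|^2\,dz_0+o(1).$$
The right side does not tend to $0$. By Theorem 1, neither does $\|y-y_\Psi\|$. ∎

## References

[BG] R. V. Bessonov and P. V. Gubkin, *Direct and inverse spectral continuity for Dirac operators*, 2025.

[C] X. Chen, *Failure of fixed-profile modified scattering and generalized modified scattering for the 1D defocusing cubic NLS*, arXiv:2608.02534.

[CL] G. Chen and J. Liu, *Long-time asymptotics of the modified KdV equation in weighted Sobolev spaces*, Forum Math. Sigma **10** (2022); arXiv:1903.03855.

[D] S. A. Denisov, *Continuous analogs of polynomials orthogonal on the unit circle and Krein systems*, Int. Math. Res. Surv. (2006), Art. ID 54517.

[DZ1] P. Deift and X. Zhou, *A steepest descent method for oscillatory Riemann–Hilbert problems*, Bull. Amer. Math. Soc. **26** (1992), 119–124.

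[DZ2] P. Deift and X. Zhou, *A steepest descent method for oscillatory Riemann–Hilbert problems. Asymptotics for the MKdV equation*, Ann. of Math. **137** (1993), 295–368.

[DZ3] P. Deift and X. Zhou, *Long-time asymptotics for solutions of the NLS equation with initial data in a weighted Sobolev space*, Comm. Pure Appl. Math. **56** (2003), 1029–1077.

[HKV] B. Harrop-Griffiths, R. Killip and M. Vişan, *Sharp well-posedness for the cubic NLS and mKdV in $H^s(\mathbb R)$*, Forum Math. Pi **12** (2024).

[I] A. R. Its, *Asymptotics of solutions of the nonlinear Schrödinger equation and isomonodromic deformations of systems of linear differential equations*, Soviet Math. Dokl. **24** (1981), 452–456.

[SW] J. Sylvester and D. P. Winebrenner, *Linear and nonlinear inverse scattering*, SIAM J. Appl. Math. **59** (1999), 669–699.

[TT] T. Tao and C. Thiele, *Nonlinear Fourier analysis*, arXiv:1201.5129.

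[VY] A. Volberg and P. Yuditskii, *On the inverse scattering problem for Jacobi matrices with the spectrum on an interval, a finite system of intervals or a Cantor set of positive length*, Comm. Math. Phys. **226** (2002), 567–605.

[ZM] V. E. Zakharov and S. V. Manakov, *Asymptotic behavior of non-linear wave systems integrated by the inverse scattering method*, Soviet Phys. JETP **44** (1976), 106–112.
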